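\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Bez}{Bez}
\DeclareMathOperator{\Res}{Res}
\newcommand{\eps}{\varepsilon}
\newcommand{\oo}{\mathfrak o}
\newcommand{\pp}{\mathfrak p}
\newcommand{\cc}{\mathfrak c}
\newcommand{\nn}{\mathfrak n}
\newcommand{\bb}{\mathfrak b}
\newcommand{\LL}{\mathfrak L}
\newcommand{\kk}{\mathbf k}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\Nm}{\mathrm N}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
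\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Subconvex bounds with a saving independent of the rank]{Horizontal subconvex bounds for $\U_{n+1}\times\U_n$ with a saving independent of the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound central $L$-values on definite unitary groups $\U_{n+1}\times\U_n$ for pairs of principal level $\cc$ whose conductor does not drop. The level may be any ideal composed of split primes. In every rank $n\ge2$, we improve upon convexity by a factor $\Nm(\cc)^{1/44}$, and by $\Nm(\cc)^{n/(4n+2)-\eps}$ when $\cc$ is prime.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Hu and Nelson \cite{HN} proved a subconvex bound on $\U_{n+1}\times\U_n$ in which the ramified prime $\pp$ may vary. Their representations have principal level $\pp^m$ with $m$ even. Their saving over convexity is $T^{-\delta}$, where $T$ is the norm of the level and $\delta\asymp n^{-3}$. Among the problems they leave open are to improve the exponent, to determine which representations are covered, and to treat odd $m$ \cite[Remarks 1.3, 1.7, 1.8]{HN}.

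This paper addresses these three problems. We allow any number of ramified primes, with any exponents. The local hypothesis becomes a condition on the conductor, and $\delta$ becomes an absolute constant.

\subsection{Branching coefficients}
Let $E/F$ be a CM extension, and let $\mathbb A$ be the adele ring of $F$. Let $V$ be a totally positive-definite hermitian space over $E$ with orthogonal basis $e_1,\dots,e_n,e$, where $n\ge2$. Set $V_H:=e^\perp$ and $(G,H):=(\U(V),\U(V_H))$.

We fix a finite set $S$ of places, containing the archimedean places and at least one finite place. We take it large enough in the following sense. Outside $S$, the extension $E/F$ is unramified and the basis spans a self-dual lattice, with stabilizers $K_v$ and $K_{H,v}$. Moreover $G(\mathbb A)=G(F)G(F_S)\prod_{v\notin S}K_v$, and likewise for $H$.

Let $(\pi,\sigma)$ be a locally distinguished pair of automorphic representations of $G$ and $H$, tempered inside a finite set $S'\supseteq S$ and unramified outside it. Its branching coefficient $\mathcal L(\pi,\sigma)$ is defined by
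\begin{equation}\label{eq:branching}
\Bigl|\int_{H(F)\backslash H(\mathbb A)}\varphi\,\overline{\varphi'}\Bigr|^2=\mathcal L(\pi,\sigma)\int_{H(F_{S'})}\langle h\varphi,\varphi\rangle\langle\varphi',h\varphi'\rangle\,dh
\end{equation}
for $\varphi\in\pi$ and $\varphi'\in\sigma$ unramified outside $S'$; see \cite[\S3.7]{Ne}. For everywhere tempered pairs, it equals $L^{(S')}(\pi_E\otimes\sigma_E^\vee,1/2)$ up to adjoint $L$-values at $1$ and bounded factors \cite{BPCZ}.

\subsection{Main result}
We fix a family $\mathcal F$ of triples $(\pi,\sigma,\cc)$ with the following properties.
\begin{enumerate}[(a)]
\item The pair $(\pi,\sigma)$ is locally distinguished, and $\cc$ is an ideal of $F$ whose prime factors lie outside $S$ and split in $E$.
\item At the finite places in $S$, both representations are tempered and have vectors fixed by compact open subgroups depending only on $\mathcal F$. Their archimedean components lie in a fixed finite set.
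\item Away from $S$ and $\cc$, both representations are unramified. At the split places among these, $\sigma$ is $\frac12$-tempered. (This holds for every generic unitary representation.)
\item For each $\pp^m\parallel\cc$, the representations $\pi_\pp$ of $\GL_{n+1}(F_\pp)$ and $\sigma_\pp$ of $\GL_n(F_\pp)$ are tempered and have nonzero vectors fixed by the principal congruence subgroups of level $\pp^m$. The conductor of $\pi_\pp\times\sigma_\pp^\vee$ is $\pp^{mn(n+1)}$.
\end{enumerate}
We take $S':=S\cup\{\pp\mid\cc\}$ and write $T:=\Nm(\cc)$ for the absolute norm. The primes dividing $\cc$ contribute $T^{2n(n+1)}$ to the conductor, so the convexity bound is $T^{n(n+1)/2+\eps}$.

\begin{example}
Condition (d) holds for the principal series induced by unitary characters $\chi_i$ and $\eta_j$ of conductor dividing $\pp^m$, provided that each $\chi_i/\eta_j$ has conductor $\pp^m$. This includes the twist of an unramified tempered pair by any character of conductor $\pp^m$, for instance a quadratic one. It also holds for every tempered pair satisfying the local hypothesis of \cite{HN}; see Remark \ref{rmk:contains}.
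\end{example}

Define
\[
r(1):=\tfrac12,\qquad r(2):=r(3):=1,\qquad r(m):=2\lfloor(m+2)/6\rfloor\quad(m\ge4).
\]

\begin{theorem}\label{thm:main}
For all $(\pi,\sigma,\cc)\in\mathcal F$, we have
\begin{equation}\label{eq:main1}
\mathcal L(\pi,\sigma)\ll_{\mathcal F}T^{n(n+1)/2-1/44}.
\end{equation}
If $\cc=\pp^m$, then uniformly in $\pp$ and $m\ge1$,
\begin{equation}\label{eq:main2}
\mathcal L(\pi,\sigma)\ll_{\mathcal F,\eps}T^{n(n+1)/2-\delta+\eps},\qquad\delta=\frac n{2n+1}\cdot\frac{r(m)}m\ge\frac4{45}.
\end{equation}
\end{theorem}

Thus $\delta=n/(4n+2)$ for $m\in\{1,2,4\}$, and $\delta\to n/(6n+3)$ as $m\to\infty$.

\begin{remark}
Setting $n=1$ in $n/(4n+2)$ gives the exponent of Iwaniec--Sarnak \cite{IS}, which Nelson \cite[Remark 1.4]{Ne} identifies as the outcome of an optimized argument in rank one. One would like this exponent for every $\cc$, and we do not prove that. Conductor dropping and inert primes are also not treated here.
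\end{remark}

\subsection{Related results}
In the normalization of \eqref{eq:main2}, the main theorem of \cite{HN} allows, for even $m$ and $\vartheta$-tempered $\sigma$, any
\[
\delta<\frac{1-2\vartheta}{2(A+1-2\vartheta)},\qquad A=(2(n+1)^2-n)(n+1).
\]
Marshall \cite{Ma} allows $\delta<1/(4n^2+6n+6)$ for fixed $\pp$, even $m$, and principal series away from the walls. For $n=2$ and $\vartheta=0$ these thresholds are $1/98$ and $1/34$, so \eqref{eq:main2} is stronger than both in every rank $n\ge2$.

The archimedean aspect is due to Nelson \cite{Ne}, building on \cite{NV}. For $\GL_{n+1}\times\GL_n$ in the $t$-aspect, Yang \cite{Ya} obtains the analogue of $\delta\asymp n^{-2}$, and of $\delta\asymp n^{-1}$ in the tempered case. Hu and Nelson \cite{HN2} have extended their bound to standard $L$-functions, again at even depth.

\subsection{Division of the proof}
We use amplification \cite{IS}, as do the works above. The local input is different.

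In \S\ref{sec:vectors}, we construct irreducible representations $\pi_0\subset\pi_\pp$ and $\sigma_0\subset\sigma_\pp$ of the maximal compact subgroups, with an embedding $\iota:\sigma_0\to\pi_0$. The task becomes to show that many rational translates of $\iota(\sigma_0)$ are nearly orthogonal.

In \S\ref{sec:volume}, we treat $m\ge2$ by a volume bound of the kind introduced by Marshall. We interpret it as a count of factorizations of a polynomial, and estimate it on average. The average saving has exponent proportional to $n$, which matches the cost of the amplifier.

In \S\ref{sec:bilinear}, we treat $m=1$, where cancellation is needed. Local functional equations and the Plancherel formula reduce the problem to hypergeometric character sums.

In \S\ref{sec:completion}, we combine these estimates with counts of rational points on the sphere $G/H$.

\section{Notation}\label{sec:notation}

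\subsection{Local fields}
Until \S\ref{sec:completion}, $F$ denotes the completion of our number field at a prime $\pp$. It has ring of integers $\oo$, uniformizer $\varpi$, and residue field $\kk$ of cardinality $q$. Implied constants depend only on $n$ and the number field. We fix $m\ge1$ and a character $\psi$ of $F$ that is trivial on $\pp^m$ but not on $\pp^{m-1}$.

Inside $\GL_N$, let $U_N$ be the upper unipotent subgroup, on which $\psi$ defines the usual generic character. Let $Q_N$ be the subgroup with last row $e_N^*=(0,\dots,0,1)$. Put $K_N:=\GL_N(\oo)$, and let $K_N(j)$ be its principal congruence subgroup of level $\pp^j$. We embed $\GL_{N-1}$ as the upper-left block. We abbreviate $K:=K_{n+1}$, $K_H:=K_n$, $H:=\GL_n(F)$, $e:=e_{n+1}$ and $e^*:=e_{n+1}^*$, and give $K_H$ volume one.

\subsection{Whittaker models}
We identify a tempered irreducible representation $\Pi$ of $\GL_N(F)$ with its $\psi$-Whittaker model. Set $L^2_N:=L^2(U_N\backslash\GL_N(F),\psi)$. Restriction embeds $\Pi$ in $L^2_{N-1}$. The image contains the smooth compactly supported functions, and the induced inner product is $\GL_N(F)$-invariant \cite{Be}.

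For $f\in L^2_N$ and tempered $\rho$, define $\hat f(\rho)$ by $\langle\hat f(\rho),W\rangle=\int f\overline W$ for $W\in\rho$, initially when this converges. The Whittaker--Plancherel formula \cite[\S2]{BP} states that
\[
\langle f_1,f_2\rangle=\int\langle\hat f_1(\rho),\hat f_2(\rho)\rangle\,d\mu_N(\rho),
\]
where $\mu_N$ is a multiple of the Plancherel measure.

We use two functional equations from \cite{JPSS}. Let $w_N$ be the antidiagonal permutation matrix. For $W\in\Pi$ and $h\in\GL_{N-1}(F)$, put
\[
\widetilde W(g):=W(w_N\,{}^tg^{-1}),\qquad W^\sharp(h):=W\begin{pmatrix}0&1\\h&0\end{pmatrix}=\widetilde W(w_{N-1}{}^th^{-1}).
\]
If $\rho$ has rank $N-1$ and $W'\in\rho$, then
\begin{equation}\label{eq:FE1}
\int W^\sharp\,\overline{W'}\,|\det|^{s-1/2}=\omega_\rho(-1)^{N-1}\gamma(s,\Pi\times\rho^\vee,\psi)\int W\,\overline{W'}\,|\det|^{s-1/2}.
\end{equation}
We abbreviate $\gamma(\,\cdot\,):=\gamma(\frac12,\,\cdot\,,\psi)$, which has modulus one for tempered pairs. Thus $W\mapsto W^\sharp$ is the unitary operator on $L^2_{N-1}$ with spectral multiplier
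\begin{equation}\label{eq:multiplier}
\Gamma_\Pi(\rho):=\omega_\rho(-1)^{N-1}\gamma(\Pi\times\rho^\vee).
\end{equation}
If instead $\rho$ has rank $N$ and $\phi$ is a Schwartz function on $F^N$, put $Z(s,W,W',\phi):=\int W\overline{W'}(g)\phi(e_N^*g)|\det g|^s\,dg$. Then
\begin{equation}\label{eq:FE2}
Z(1-s,\widetilde W,\widetilde{W'},\hat\phi)=\omega_\rho(-1)^{N-1}\gamma(s,\Pi\times\rho^\vee,\psi)\,Z(s,W,W',\phi).
\end{equation}
Both sides converge absolutely for $0<s<1$.

\section{Construction of test vectors}\label{sec:vectors}
For even $m$, support properties like those below were obtained in \cite[\S9]{HN} and \cite[\S3]{HN2}. The construction here does not depend on parity.

\subsection{The finite Kirillov model}
Let $\cK_N$ be the representation of $Q_N(\oo/\pp^m)$ induced by the character $\psi$ of $U_N(\oo/\pp^m)$. It has dimension $\asymp q^{mN(N-1)/2}$. For a subspace $Y\subseteq\kk^N$, put
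\[
U_Y:=1+\varpi^{m-1}\Hom(\kk^N/Y,Y)\le\GL_N(\oo/\pp^m).
\]

\begin{lemma}\label{lem:finite}
\begin{enumerate}[(i)]
\item $\cK_N$ is irreducible. It is the only irreducible representation of $Q_N(\oo/\pp^m)$ containing a nonzero $\psi$-eigenvector for $U_N(\pp^{m-1})$.
\item If $0\ne Y\subseteq\ker e_N^*$, then $\cK_N$ has no nonzero $U_Y$-fixed vector.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We induct on $N$. The characters of the last-column subgroup are $u\mapsto\psi(\xi u)$, for row vectors $\xi$. The primitive $\xi$ form one $\GL_{N-1}$-orbit, and $e_{N-1}^*$ has stabilizer $Q_{N-1}$. By Clifford theory, induction identifies the irreducible representations of $Q_{N-1}$ with those of $Q_N$ lying over this orbit. It carries $\cK_{N-1}$ to $\cK_N$.

An eigenvector as in (i) has a nonzero component at some $\xi\equiv e_{N-1}^*\pmod\pp$, and this component is again an eigenvector. After translating by $K_{N-1}(1)$ we may take $\xi=e_{N-1}^*$, and the inductive hypothesis applies.

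(ii) The group $Q_N$ permutes these $Y$, so it suffices to show that a $U_Y$-fixed function vanishes at $1$. Let $i<N$ be minimal with $Y\subseteq\langle e_1,\dots,e_i\rangle$, and choose $y\in Y$ with $y_i\ne0$. The elements $1+t\varpi^{m-1}ye_{i+1}^*$ lie in $U_Y\cap U_N$, and $\psi$ is nontrivial on them.
\end{proof}

Let $\Pi$ be tempered and irreducible, with $\Pi^{K_N(m)}\ne0$. Let $W\in\Pi^{K_N(m)}$ and $a=\diag(a_1,\dots,a_N)$. Then $W(a)=0$ unless $|a_1|\le\dots\le|a_N|$. In that case the Iwahori factorization of $K_N(m)$ gives
\begin{equation}\label{eq:iwahori}
W(a)=W'(1),\qquad W':=\text{the $K_N(m)$-average of }\Pi(a)W.
\end{equation}
Let $\cK(\Pi)$ be the space of $W\in\Pi$ whose restriction to $\GL_{N-1}(F)$ is supported on $U_{N-1}K_{N-1}$ and is $K_{N-1}(m)$-invariant. Let $\Pi_0$ be its span under $K_N$.

\begin{lemma}\label{lem:types}
\begin{enumerate}[(i)]
\item $\cK(\Pi)$ lies in $\Pi^{K_N(m)}$, and is the only copy of $\cK_N$ there.
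\item $\Pi_0$ is irreducible, and $\dim\Pi_0\ll\dim\cK_N$.
\item For $W,W'\in\cK(\Pi)$ and $h\in\GL_{N-1}(F)-K_{N-1}$, we have $\langle hW,W'\rangle=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By the Iwasawa decomposition and \eqref{eq:iwahori}, some $W\in\Pi^{K_N(m)}$ has $W(1)\ne0$. Hence $\cK_N$ occurs in $\Pi^{K_N(m)}$. If $|a_j|<|a_{j+1}|$, then the functional $W\mapsto W(a)$ is invariant under $U_Y$ for $Y=\langle e_1,\dots,e_j\rangle$. By Lemma \ref{lem:finite}(ii), it vanishes on every copy of $\cK_N$. So each copy lies in $\cK(\Pi)$, and equals it for dimension reasons.

(ii) Irreducibility follows from (i). For $m=1$, every irreducible representation of $\GL_N(\kk)$ has dimension $\ll q^{N(N-1)/2}$ \cite{Gr}.

For $m\ge2$, the characters $1+x\mapsto\psi(\tr x\tau)$ of $K_N(m-1)$ occurring in $\Pi_0$ have equal multiplicities, and the corresponding $\tau\in\Mat_N(\kk)$ form one conjugacy class. Such a character has a $Q_N$-conjugate restricting to $\psi$ on $U_N(\pp^{m-1})$ exactly when $e_N^*$ is $\tau$-cyclic. This holds for some $\tau$ in the class. It therefore holds for a proportion at least $(1-1/q)^N$ of the class. The corresponding eigenspaces lie in $\cK(\Pi)$, by (i) and Lemma \ref{lem:finite}(i).

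(iii) By the Cartan decomposition and the symmetry $h\leftrightarrow h^{-1}$, we may take $h$ diagonal, with its first $j$ entries of equal absolute value $>1$ and the others smaller. Then $hW$ is fixed by $1+\varpi^{m-1}\Mat_{j\times(N-j)}(\oo)$. The average of $W'$ over this group is zero by Lemma \ref{lem:finite}(ii).
\end{proof}

\subsection{Pairs of representations}
Let $(\pi,\sigma)$ be a local pair as in (d). For $x\in\sigma_0$, let $\iota x\in\cK(\pi)$ be the vector whose restriction to $H$ is
\[
f_x:=c\cdot x\cdot1_{U_nK_H}.
\]
The map $\iota$ is nonzero and $K_H$-equivariant. We choose $c>0$ to make it an isometry. By Lemma \ref{lem:types}(iii) and Schur orthogonality,
\begin{equation}\label{eq:localperiod}
\int_H\langle h\iota x,\iota x\rangle\langle x,hx\rangle\,dh=\frac{\|x\|^4}{\dim\sigma_0}.
\end{equation}

\begin{lemma}\label{lem:sharp}
We have $L(s,\pi\times\sigma^\vee)=1$, and $(\iota x)^\sharp=\eta f_x$ for a constant $\eta$ of modulus one.
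\end{lemma}
\begin{proof}
By the conductor hypothesis and the choice of $\psi$, the factor $\epsilon(s,\pi\times\sigma^\vee,\psi)$ is a constant of modulus one. Apply \eqref{eq:FE1} to $\iota x$ and $x$. The integral on the right is the constant $\|f_x\|^2/c$. By the support of $K(m)$-fixed Whittaker functions, the left side is a power series in $q^s$ with constant term $\langle(\iota x)^\sharp,f_x\rangle/c$.

So the gamma factor is a power series in $q^s$. This forces the polynomial $1/L(s,\pi\times\sigma^\vee)$ in $q^{-s}$ to be $1$. Hence $\langle(\iota x)^\sharp,f_x\rangle=\eta\|f_x\|^2$ with $|\eta|=1$. Since $\|(\iota x)^\sharp\|=\|f_x\|$, equality holds in Cauchy--Schwarz.
\end{proof}

\begin{remark}\label{rmk:contains}
Suppose that a tempered pair is stable at depth $\pp^m$ in the sense of \cite{HN}. Then \cite[Lemma 9.4]{HN} provides $W\in\pi$ and $W'\in\sigma$ with nonzero local period, where $W$ is localized at a parameter for which $e$ and $e^*$ are cyclic. By the proof of Lemma \ref{lem:types}(ii), both $W$ and $W^\sharp$ are supported on $U_nK_H$. So both integrals in \eqref{eq:FE1} are constant, and they are nonzero by multiplicity one. The gamma factor is therefore constant, which for a tempered pair gives (d).
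\end{remark}

Suppose now that $m\ge2$, and put $k:=\lfloor m/2\rfloor$. For $\tau\in\Mat_{n+1}(\oo/\pp^k)$, let $\pr_\tau$ be the projector in $\pi_0$ onto the character $1+x\mapsto\psi(\tr x\tau)$ of $K(m-k)$. Write $\tau_H$ for the upper-left block, and define $\pr_{\tau_H}$ on $\sigma_0$ in the same way.

The parameters occurring in $\pi_0$ are conjugate, so they share a characteristic polynomial $P$. Those occurring in $\sigma_0$ share a polynomial $P_H$. Let $\cO$ be the set of $\tau$ such that $\tau$ and $\tau_H$ have characteristic polynomials $P$ and $P_H$. Then $\pr_\tau\iota=\pr_\tau\iota\pr_{\tau_H}$, and this vanishes unless $\tau\in\cO$.

\begin{lemma}\label{lem:mass}
The polynomials $P$ and $P_H$ are coprime modulo $\pp$, and
\[
\|\pr_\tau\iota x\|^2\ll q^{-kn}\|\pr_{\tau_H}x\|^2.
\]
\end{lemma}
\begin{proof}
Suppose that $\pr_\tau\iota x\ne0$. If $\tau$ preserved a nonzero subspace $Y\subseteq\ker e^*$ modulo $\pp$, then its character would be trivial on $U_Y$. This contradicts Lemma \ref{lem:finite}(ii), so $e^*$ is $\tau$-cyclic. By Lemma \ref{lem:sharp}, the same argument applies to $\widetilde{\iota x}$, so $e$ is $\tau$-cyclic. These two conditions are equivalent to coprimality \cite[Lemma 4.6]{HN}.

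The last-column subgroup acts on $f_x(h)$ through the last row of $h$. So $\pr_\tau$ factors through restriction to a set on which $e_n^*h$ is prescribed modulo $\pp^k$. This set has measure $\ll q^{-kn}$ in $K_H$. The mean of $|f_x|^2$ on $Q_n(\oo)h$ is a constant times the squared norm of the projection of $hx$ to $\cK(\sigma)$. That squared norm is at most $\|x\|^2$, and its average over $h$ is $\|x\|^2\dim\cK_n/\dim\sigma_0\gg\|x\|^2$. Hence $\|\pr_\tau\iota x\|^2\ll q^{-kn}\|x\|^2$. Apply this to $\pr_{\tau_H}x$.
\end{proof}

\section{Volume bounds}\label{sec:volume}

\subsection{Statement of result}
We continue to assume $m\ge2$, and put $a:=\lfloor(k+1)/3\rfloor$. We say that $g,g'\in K$ are \emph{close} if
\begin{itemize}
\item for $k=1$: the vectors $ge$ and $g'e$ are proportional modulo $\pp$;
\item for $k\ge2$: $(ge,e^*g^{-1})\equiv(t\,g'e,\,t^{-1}e^*g'^{-1})\pmod{\pp^a}$ for some unit $t$.
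\end{itemize}
This is a left-invariant equivalence relation. For a given block $\tau_H$, set
\[
\varrho_{\tau_H}(g):=q^{-kn}\,\#\{\tau\in\cO\text{ with upper-left block }\tau_H:\ g^{-1}\tau g\in\cO\}.
\]

\begin{theorem}\label{thm:volume}
If no two of $g_1,g_2,\dots\in K$ are close, then $\sum_j\varrho_{\tau_H}(g_j)\ll m^n$.
\end{theorem}

\subsection{Reduction to polynomials}
Fix an element of $\cO$ with block $\tau_H$. Lift it to $\tau=\left(\begin{smallmatrix}\tau_H&b\\b^*&t_0\end{smallmatrix}\right)$ over $\oo$, and lift $P$ and $P_H$ accordingly. Then
\[
P=(X-t_0)P_H-b^*\adj(X-\tau_H)\,b.
\]
By coprimality, $b$ is $\tau_H$-cyclic, and $b$ and $P$ determine $b^*$ and $t_0$. So the elements of $\cO$ with block $\tau_H$ are the $y^{-1}\tau y$, with $y\in\oo[\tau_H]^\times$ taken modulo $\pp^k$.

For $g\in K$ and such a $y$, put $v:=yge$, $v^*:=e^*g^{-1}y^{-1}$, and
\begin{gather*}
B:=v^*\adj(X-\tau)e,\qquad C:=e^*\adj(X-\tau)v,\\
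\Theta(y):=v^*\adj(X-\tau)v-P_H.
\end{gather*}
Since $e$ and $e^*$ are cyclic, $v^*\mapsto B$ and $v\mapsto C$ are isomorphisms onto the polynomials of degree $\le n$. The polynomial $\Theta(y)$ has degree $<n$, and $\varrho_{\tau_H}(g)$ is $q^{-kn}$ times the number of solutions of $\Theta(y)\equiv0\pmod{\pp^k}$.

Let $w$ and $w^*$ consist of the first $n$ coordinates of $ge$ and $e^*g^{-1}$. Block inversion of $X-\tau$ gives
\begin{equation}\label{eq:factor}
P_H\,\Theta(y)=BC-P_H^2+P\cdot w^*\adj(X-\tau_H)\,w.
\end{equation}
The last term does not depend on $y$.

Let $\Bez(B,C)$ be the B\'ezout matrix, that is, the $n\times n$ coefficient matrix of the last fraction below. For monic $D$ of degree $n$, write $[\,\cdot\,]_D$ for the remainder modulo $D$. Lagrange interpolation gives
\begin{equation}\label{eq:bezout}
\frac{B[YC]_D-C[YB]_D}D=\Res_{X'}\frac{Y(X')}{D(X')}\cdot\frac{B(X)C(X')-C(X)B(X')}{X-X'},
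\end{equation}
where $\Res$ is the sum of the finite residues. The residue pairing on $\oo[X]/(D)$ is perfect, so this linear map of $Y$ has the same elementary divisors as $\Bez(B,C)$. We use this in two ways.

First, replacing $y$ with $y(1+\epsilon Y(\tau_H))$ changes $(B,C)$ to first order by $\epsilon(-[YB]_{P_H},[YC]_{P_H})$. So \eqref{eq:bezout} with $D=P_H$ is the derivative of $\Theta$.

Second, if the coefficient of $X^n$ in $B$ is a unit, we may take $D$ proportional to $B$. Then $\Bez(B,C)$ is equivalent to multiplication by $C$ on $\oo[X]/(B)$. Any $B\not\equiv0\pmod\pp$ can be put in this form by an unramified extension and an invertible change of variables in binary forms of degree $n$. These operations preserve the elementary divisors. In particular, the corank of $\Bez(B,C)$ modulo $\pp$ is the degree of the gcd of the binary forms $B$ and $C$.

\subsection{Counting factorizations}

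\begin{lemma}\label{lem:count}
Let $a\ge1$ and $0\le s_1,\dots,s_n\le a$. Consider pairs $(B,C)$ of degree $\le n$ over $\oo/\pp^a$ such that $BC\equiv P_H^2\pmod P$ and $\Bez(B,C)$ has elementary divisors $\varpi^{s_l}$. Up to the scaling $(t^{-1}B,tC)$, the number of such pairs is
\[
\ll\prod_{s_l=0}q^{2a-1}\prod_{0<s_l<a}q^{2(a-s_l)}.
\]
\end{lemma}
\begin{proof}
Put $n_j:=\#\{l:s_l\le j\}$. It suffices to show that the number of pairs, without scaling, is $\ll q^{n_0+1}\prod_{j=1}^{a-1}q^{2n_j+1}$.

We first count modulo $\pp$. If the residue characteristic is at most $2n$, then $q=O(1)$ and there is nothing to prove. Otherwise, consider the binary form $R=BC$ of degree $2n$. It is coprime to $P$ and has at most $n+n_0$ distinct zeros. Each $R$ arises from $O(q)$ pairs.

The forms $\prod_{i=1}^s\ell_i^{m_i}$ with distinct zeros of prescribed multiplicities make up a smooth variety. Its tangent space consists of the multiples of $\prod\ell_i^{m_i-1}$. On the subvariety $R\equiv P_H^2\pmod P$, tangent vectors are also divisible by $P$. So this subvariety has dimension at most $\max(0,s-n)\le n_0$. It has bounded degree, and hence $O(q^{n_0})$ points.

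To count lifts, put $\phi:=C/B$. This is defined in $(\oo/\pp^a)((X^{-1}))$ because $B\not\equiv0\pmod\pp$. Two pairs with the same $\phi$ satisfy $C_1^2\equiv C_2^2\pmod P$. There are $O(1)$ square roots of $1$ in $(\oo/\pp^a)[X]/(P)$. For odd $q$ this is Hensel's lemma. For the finitely many even $q$, note that a root $x\equiv1\pmod{2\pp}$ satisfies $2(x-1)=0$. So it suffices to count the $\phi$.

Let $1\le i<j\le a$ be such that $n_i=\dots=n_{j-1}=:N$. We claim that there are $\beta,\beta'$ of degree $\le N$ with
\begin{equation}\label{eq:pade}
C\beta\equiv B\beta'\pmod{\pp^j},\qquad\beta\not\equiv0\pmod\pp.
\end{equation}
This asks for a primitive solution of a linear system. It is unaffected by unramified extension and change of variables, so we may assume that $B$ has unit leading coefficient. If $N=n$, take $(\beta,\beta')=(B,C)$. Otherwise, the kernel of multiplication by $C$ modulo $(B,\pp^j)$ contains a free summand of rank $n-N$. It therefore contains a primitive $\beta$ of degree $\le N$, which proves the claim.

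Fix $\phi$ modulo $\pp^i$. Let $\Lambda$ be the lattice of pairs $(\beta,\beta')$ over $\oo$, of degree $\le N$, with $\beta\phi\equiv\beta'\pmod{\pp^i}$. It has rank $2N+2$. A solution of \eqref{eq:pade} is a primitive vector of $\Lambda$, and its class in the projective space of $\Lambda/\pp^{j-i}\Lambda$ determines $\phi$ modulo $\pp^j$. So there are at most $2q^{(2N+1)(j-i)}$ extensions of $\phi$ from $\pp^i$ to $\pp^j$. At most $n+1$ such steps lead from $\pp$ to $\pp^a$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:volume}}
Suppose first that $k=1$. By \eqref{eq:factor}, every solution $y$ makes $C$ divide one nonzero polynomial over $\kk$. So the line through $yge$ has $O(1)$ possibilities. Hence $\varrho_{\tau_H}(g)$ is bounded by a constant divided by the size of the $\kk[\tau_H]^\times$-orbit of $[ge]\in\mathbb P^n(\kk)$. Since $\tau_H$ is cyclic, there are at most $2^{n+1}$ orbits. The result follows.

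Suppose now that $k\ge2$. Let $y_0$ be a solution modulo $\pp^a$, with associated exponents $s_l$. Write $y=y_0(1+\varpi^aY(\tau_H))$. After linear changes of coordinates, the components of $\Theta$ with $s_l<a$ take the form
\[
\Theta_l(y_0)+\varpi^{a+s_l}\bigl(Y_l+\varpi G_l(Y)\bigr),
\]
where the $G_l$ are integral power series. The substitution $Y_l\mapsto Y_l+\varpi G_l(Y)$ preserves measure. So the proportion of $y\equiv y_0\pmod{\pp^a}$ that are solutions modulo $\pp^k$ is at most $\prod_{s_l<a}q^{-(k-a-s_l)}$.

There are at most $q^{an}$ classes $y_0$. For each of them, the $g_j$ for which it is a solution give pairs $(B,C)$ as in Lemma \ref{lem:count}, by \eqref{eq:factor}. These pairs are distinct up to scaling. Therefore
\[
\sum_j\varrho_{\tau_H}(g_j)\ll\sum_{s_1,\dots,s_n}\ \prod_{s_l=0}q^{3a-1-k}\prod_{0<s_l<a}q^{3a-s_l-k}\le(a+1)^n,
\]
because $k\ge3a-1$. \qed

\section{Bilinear forms estimates in depth zero}\label{sec:bilinear}
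In this section $m=1$.

\subsection{The Plancherel measure}
Let $\Omega_N$ be the set of tempered irreducible $\rho$ with $\rho^{K_N(1)}\ne0$. Up to unramified twists, the cuspidal support of $\rho$ is a multiset of cuspidal representations $\kappa$ of the groups $\GL_{\deg\kappa}(\kk)$. We call this multiset the \emph{type} of $\rho$. We may write $\rho$ uniquely as a parabolic induction $\times_\kappa\rho_\kappa$, where the type of $\rho_\kappa$ consists of $j_\kappa$ copies of $\kappa$.

The corresponding parabolic induction over $\kk$ has a unique generic constituent, which occurs once. By Lemma \ref{lem:types}, this constituent is $\rho_0$. The Plancherel formula, applied to its character, shows that the mass of a type is proportional to $\dim\rho_0$. We rescale $\mu_N$, and with it $\hat f$, so that $\mu_N(\Omega_N)=1$. By Green's dimension formula \cite{Gr}, a type then has mass
\begin{equation}\label{eq:typemass}
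\prod_\kappa\frac{q_\kappa^{j_\kappa(j_\kappa-1)/2}}{\prod_{i=1}^{j_\kappa}(q_\kappa^i-1)},\qquad q_\kappa:=q^{\deg\kappa}.
\end{equation}

The Plancherel density is given by the adjoint gamma factor \cite[\S2]{BP}. If two depth-zero representations have disjoint types, then with our choice of $\psi$ their gamma factor is a constant of modulus one, depending only on the types. So on each type, $\mu_N$ is proportional to the product of the measures for the $\rho_\kappa$. By \eqref{eq:typemass}, it equals that product. We write simply $\mu$.

Write $\rho=\rho_1\times\rho_2$, where $\rho_1$ collects the $\kappa$ occurring in the type of $\sigma$. Let $\Omega_j^\circ\subseteq\Omega_j$ consist of the representations whose type is disjoint from that of $\sigma$. There are $O(1)$ types for $\rho_1$, so \eqref{eq:typemass} gives
\begin{equation}\label{eq:overlap}
\mu\{\rho\in\Omega_n:\rho_1\text{ has rank }d\}\ll q^{-d},\qquad\mu(\Omega_j^\circ)=1-O(1/q).
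\end{equation}
Since $L(s,\pi\times\sigma^\vee)=1$, the types of $\pi$ and $\sigma$ are disjoint.

\subsection{Statement of result}
The completion of $\pi$ is $L^2_n$. Let $\pr_d$ be its spectral projector onto the first set in \eqref{eq:overlap}. For column vectors $u$ and row vectors $u'$ over $\oo$, put $n^+(u):=\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$ and $n^-(u'):=\left(\begin{smallmatrix}1&0\\u'&1\end{smallmatrix}\right)$. Define positive semidefinite operators on $\sigma_0$ by
\[
\langle E_d^\pm(u)x,x\rangle:=\|\pr_d\pi(n^\pm(u))\iota x\|^2\qquad(0\le d\le n).
\]
For each sign and each $u$, their sum over $d$ is $1$. They depend only on $u$ modulo $\pp$. They are unchanged when $u$ is multiplied by a unit, as one sees by conjugating by the center of $K_H$.

\begin{theorem}\label{thm:bilinear}
\begin{enumerate}[(i)]
\item We have $q^{-n}\sum_{u\in\kk^n}E_d^\pm(u)\ll q^{-d}$.
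\item Let $g=\left(\begin{smallmatrix}*&w\\w'&z\end{smallmatrix}\right)\in K$, and suppose that $t:=(e^*ge)(e^*g^{-1}e)\not\equiv0,1\pmod\pp$. Then
\[
|\langle\pi(g)\iota x,\iota x'\rangle|\ll\sum_{d=0}^nq^{-(n-d)/2}\langle E_d^-(w')x,x\rangle^{1/2}\langle E_d^+(w)x',x'\rangle^{1/2}.
\]
\end{enumerate}
\end{theorem}

By Lemma \ref{lem:sharp}, the vectors concerned are described by
\begin{align*}
(\pi(n^-(u'))\iota x)^\sharp&=\eta F_1,&F_1(h)&:=\psi(u'h^{-1}e_1)f_x(h),\\
\pi(n^+(u))\iota x'|_H&=F_2,&F_2(h)&:=\psi(e_n^*hu)f_{x'}(h).
\end{align*}
The function $\widetilde{F_1}$ has the same form as $F_2$, with $(\sigma^\vee,\bar\psi)$ in place of $(\sigma,\psi)$.

\subsection{Dependence on the spectral parameter}

\begin{lemma}\label{lem:dependence}
Let $u\in\oo^\times e_n$ and $u'\in\oo^\times e_n^*$. There are units $\zeta_1,\zeta_2$, and $K_{n-1}(1)$-invariant vectors $\alpha_1(\rho_1),\alpha_2(\rho_1)\in L^2_{n-1}$ independent of $\rho_2$, such that for all $\rho\in\Omega_n$,
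\begin{align*}
\hat F_1(\rho)|_{\GL_{n-1}}&=\omega_{\rho_2}(\zeta_1)\,\gamma(\sigma\times\rho_2^\vee)\,\alpha_1(\rho_1),\\
\hat F_2(\rho)^\sharp&=\omega_{\rho_2}(\zeta_2)\,\gamma(\sigma\times\rho_2^\vee)^{-1}\alpha_2(\rho_1).
\end{align*}
\end{lemma}
\begin{proof}
The first identity follows from the second applied to $\widetilde{F_1}$, because $\gamma(s,\sigma^\vee\times\rho_2,\bar\psi)\,\gamma(1-s,\sigma\times\rho_2^\vee,\psi)=1$. In proving the second, we may translate by the center and so take $u=-e_n$.

Plancherel inversion gives $f_{x'}=\int W_{\sigma'}\,d\mu(\sigma')$. The $W_{\sigma'}\in\sigma'$ are $K_H(1)$-fixed and of bounded norm. Only those $\sigma'$ containing $\sigma_0$ occur, and they have the type of $\sigma$.

Let $a$ be diagonal with $|a_1|\le\dots\le|a_n|$. By \eqref{eq:iwahori}, $W_{\sigma'}(a)$ is a matrix coefficient against a vector of $\cK(\sigma')$ whose norm is independent of $\sigma'$. The bound for tempered matrix coefficients \cite{CHH} gives
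\[
|W_{\sigma'}(ak_0)|\ll_{q,x'}\prod_{i<j}|a_i/a_j|^{1/2}\,(1+\log|a_n/a_1|)^{O(1)}\qquad(k_0\in K_H),
\]
uniformly in $\sigma'$. The same holds for $\widetilde{W_{\sigma'}}$. This justifies the interchanges of integration below. It also shows that $W_{\sigma'}^\sharp|\det|^{1/4}$ is bounded in $L^2_{n-1}$.

Let $W\in\rho$ be any smooth vector. Put $\phi(\xi):=\psi(\xi u)1_{(\pp^{-j})^n}(\xi)$, with $j$ large in terms of $W$. Since $f_{x'}$ is supported on $U_nK_H$,
\[
\int F_2\overline W=\int Z(\tfrac14,W_{\sigma'},W,\phi)\,d\mu(\sigma').
\]
The Fourier transform $\hat\phi$ is the normalized indicator function of a small neighborhood of $e_n^*$. So for a constant $c'$ depending only on the measures,
\[
Z(\tfrac34,\widetilde{W_{\sigma'}},\widetilde W,\hat\phi)=c'\int_{U_{n-1}\backslash\GL_{n-1}}W_{\sigma'}^\sharp\,\overline{W^\sharp}\,|\det|^{1/4}.
\]
By \eqref{eq:FE2}, $\hat F_2(\rho)^\sharp$ is a constant multiple of
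\[
\omega_\rho(-1)^{n-1}\int\gamma(\tfrac14,\sigma'\times\rho^\vee,\psi)^{-1}\,W_{\sigma'}^\sharp|\det|^{1/4}\,d\mu(\sigma').
\]
The inverse gamma factor is bounded, by temperedness. The gamma factor is the product of those for $\rho_1$ and $\rho_2$. The one for $\rho_2$ equals $\gamma(\sigma\times\rho_2^\vee)$, since the types are disjoint.
\end{proof}

\subsection{An Euler product}
The next lemma supplies the cancellation. Its method is related to Zelingher's expression of finite Bessel functions as coefficients of $L$-functions of Kloosterman sums \cite{Ze}.

\begin{lemma}\label{lem:euler}
Let $\nu\in\Omega_{n-1}$ and $\zeta\in\oo^\times$, and put
\[
J(\rho):=\frac{\omega_\rho(\zeta)\,\gamma(\sigma\times\rho^\vee)^2}{\gamma(\pi\times\rho^\vee)\,\gamma(\nu\times\rho^\vee)}.
\]
Then $\int_{\Omega_j^\circ}J\,d\mu\ll q^{-j/2}$ for $0\le j\le n$.
\end{lemma}
\begin{proof}
Both $J$ and $\mu$ factor over the $\kappa$. So the integral is the coefficient of $X^j$ in
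\[
\prod_\kappa\Bigl(1+\sum_{i\ge1}c_{\kappa,i}X^{i\deg\kappa}\Bigr),
\]
where $\kappa$ runs over the cuspidal representations outside the type of $\sigma$. Since $|J|=1$, \eqref{eq:typemass} gives $c_{\kappa,i}\ll q^{-i\deg\kappa}$. There are $O(q^{j/2})$ choices of $\kappa$ with $\deg\kappa\le j/2$. So the coefficient of $X^j$ in the logarithm of the product is
\[
\sum_{\deg\kappa=j}c_{\kappa,1}+O(q^{-j/2}).
\]
It suffices to bound this sum by $O(q^{-j/2})$ for each $j\le n$, and then exponentiate.

We may discard the $O(1)$ terms for which $\kappa$ occurs in the type of $\pi$ or $\nu$. For the others, $J$ is constant on the type, and $c_{\kappa,1}=J(\kappa)/(q^j-1)$. We must show that $\sum_\kappa J(\kappa)\ll q^{j/2}$.

Let $\kk_j$ be the extension of $\kk$ of degree $j$. Under the local Langlands correspondence \cite{BH}, the $\kappa$ of degree $j$ correspond to the Frobenius orbits of size $j$ of characters $\theta$ of $\kk_j^\times$. The central character restricts to $\theta$ on $\oo^\times$. Let $\kappa'\ne\kappa$ correspond to a character $\chi$ of $\kk_i^\times$. Inductivity of epsilon factors gives
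\[
\gamma(\kappa'\times\kappa^\vee)=\pm q^{-ij/2}\sum_{y\in(\kk_i\otimes\kk_j)^\times}\chi^{-1}(\Nm_{\kk_i}y)\,\theta(\Nm_{\kk_j}y)\,\psi(\tr y).
\]
Here the norms are taken to the indicated fields, and the sign depends only on $i$ and $j$.

Expand $J(\kappa)$ in these factors, and cancel those common to the numerator and denominator. The factors coming from $\pi$ survive. So both have the same remaining degree $D$, with $n+1\le D\le2n$, and they involve disjoint sets of characters.

We extend the sum to all $\theta$. This adds $O(q^{j/2})$ terms, each of modulus at most one. By orthogonality, the extended sum is
\[
\pm(q^j-1)q^{-jD}\sum_{\substack{y\in\mathcal A^\times,\ y'\in\mathcal B^\times\\\zeta\Nm y=\Nm y'}}\chi_{\mathcal A}(y)\,\overline{\chi_{\mathcal B}(y')}\,\psi(\tr y-\tr y'),
\]
where $\mathcal A$ and $\mathcal B$ are \'etale $\kk_j$-algebras of degree $D$.

Over $\bar\kk$, the variety and sheaf in this sum are those defining a stalk of Katz's hypergeometric complex of type $(D,D)$ with disjoint characters. By \cite[Theorem 8.4.2]{Ka}, the compactly supported cohomology is concentrated in degree $2D-1$ and has dimension at most $D$. By Deligne \cite{De}, it has weights at most $2D-1$. The inner sum is therefore at most $Dq^{j(2D-1)/2}$ in modulus, and the extended sum is $O(q^{j/2})$.
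\end{proof}

\subsection{Proof of Theorem \ref{thm:bilinear}}
(i) By symmetry we need only treat $E_d^+$. Let $f_\xi$ be the restriction of $f_x$ to the set $e_n^*h\equiv\xi\pmod\pp$. By Parseval,
\[
q^{-n}\sum_u\langle E_d^+(u)x,x\rangle=\sum_\xi\|\pr_df_\xi\|^2.
\]
For $\xi=e_n^*$, Lemma \ref{lem:types}(i) shows that $\hat f_\xi(\rho)$ is a fixed multiple of the element of $\cK(\rho)$ that agrees with $f_\xi$ on $K_{n-1}$. So its norm is independent of $\rho\in\Omega_n$. The same holds for every $\xi$, by translation. Now \eqref{eq:overlap} gives $\|\pr_df_\xi\|^2\ll q^{-d}\|f_\xi\|^2$.

(ii) For bounded $q$ this follows from Cauchy--Schwarz, so suppose that $q$ is large. Since $z$ is a unit, we may write $g=n^+(-u)\,n^-(u')\,zh$ with $h\in K_H$, $u=-w/z$ and $u'=w'h^{-1}/z$. We absorb $zh$ into $x$. The number $u'u=1-t$ is a unit. After conjugating by $K_H$, we may therefore assume that Lemma \ref{lem:dependence} applies.

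By \eqref{eq:multiplier}, the inner product to be estimated has the same modulus as
\[
\int_{\Omega_n}\Gamma_\pi(\rho)^{-1}\langle\hat F_1(\rho),\hat F_2(\rho)\rangle\,d\mu(\rho).
\]
We compute $\langle\hat F_1(\rho),\hat F_2(\rho)\rangle$ as $\langle\hat F_1(\rho)^\sharp,\hat F_2(\rho)^\sharp\rangle$. By Lemma \ref{lem:dependence} and \eqref{eq:multiplier} for $\rho$, it equals
\[
\omega_{\rho_2}(\zeta_1/\zeta_2)\,\gamma(\sigma\times\rho_2^\vee)^2\int_{\Omega_{n-1}}\Gamma_\rho(\nu)\bigl\langle\widehat{\alpha_1(\rho_1)}(\nu),\widehat{\alpha_2(\rho_1)}(\nu)\bigr\rangle\,d\mu(\nu).
\]
We have $\gamma(\rho_2\times\nu^\vee)=\gamma(\nu\times\rho_2^\vee)^{-1}$ up to values of the central characters at $-1$. So for fixed $\rho_1$ and $\nu$, the full integrand depends on $\rho_2$ only through $J(\rho_2)$, for a suitable unit $\zeta$.

We integrate first over $\rho_2$, using Lemma \ref{lem:euler}, and then apply Cauchy--Schwarz. This gives the bound
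\[
\sum_dq^{-(n-d)/2}\prod_{i=1,2}\Bigl(\int_{\rho_1\text{ of rank }d}\|\alpha_i(\rho_1)\|^2\,d\mu(\rho_1)\Bigr)^{1/2}.
\]
By Lemma \ref{lem:dependence}, the $i$th integral equals $\|\pr_dF_i\|^2/\mu(\Omega_{n-d}^\circ)$. We conclude by \eqref{eq:overlap}. \qed

\section{Completion of the proof}\label{sec:completion}
We return to the global setting. Implied constants may depend on $\mathcal F$ and $\eps$. Products over $\pp^m\parallel\cc$ of factors $O(m^n)$ are $O(T^\eps)$.

At a split prime $\pp=\mathfrak P\bar{\mathfrak P}$ outside $S$, we identify $V_{\bar{\mathfrak P}}$ with the dual of $V_{\mathfrak P}$. For $\gamma\in G(F)$, the vector $\gamma e\in V$ then has components $\gamma e$ at $\mathfrak P$ and $e^*\gamma^{-1}$ at $\bar{\mathfrak P}$.

\subsection{Vector-valued periods}
Let $v\in S$ be finite. By \cite[Lemma 5.2]{Ne}, there is a compact open subgroup $J_v$ such that every pair in $\mathcal F$ has unit vectors, fixed by $J_v$ and $J_v\cap H(F_v)$, whose local integral in \eqref{eq:branching} is $\gg1$. We shrink the $J_v$ so that $\langle ge,e\rangle\ne0$ for $g\in J_v$. Put $J:=G(F_\infty)\prod_{v\in S,\,v\nmid\infty}J_v\prod_{v\notin S}K_v$ and $J_H:=J\cap H(\mathbb A)$.

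From now on, $\pi_0$ denotes the tensor product of $\pi_\infty$ with the representations constructed in \S\ref{sec:vectors} for $\pp\mid\cc$. Define $\sigma_0$ and the isometry $\iota$ likewise, using local distinction at infinity. Put $\Phi(g):=\iota^*\pi_0(g)\iota$. It depends only on the components of $g$ at $\infty$ and $\cc$.

Let $\mathcal M$ be the Hilbert space of functions $\phi:G(F)\backslash G(\mathbb A)\to\pi_0$ with $\phi(gj)=\pi_0(j)^{-1}\phi(g)$ for $j\in J$. Fix finite sets of representatives for $G(F)\backslash G(\mathbb A)/J$ and $H(F)\backslash H(\mathbb A)/J_H$, supported at the finite places of $S$. They do not depend on $\cc$, so $\sup\|\phi\|\ll\|\phi\|_{L^2}$.

Using the chosen vectors at $S$ and spherical vectors elsewhere, we view an orthonormal basis $\{x_i\}$ of $\pi_0$ as a set of automorphic forms. Then
\[
\phi_\pi(g):=(\dim\pi_0)^{-1/2}\sum_i\overline{x_i(g)}\,x_i
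\]
is a unit vector in $\mathcal M$. In the same way, $\sigma$ gives a $\sigma_0$-valued form $u$ on $H(\mathbb A)$, with $\sup\|u\|\ll1$. Put
\[
\cP(\phi):=\int_{H(F)\backslash H(\mathbb A)}\langle\phi(h),\iota u(h)\rangle\,dh.
\]
By Schur's lemma, $\int\iota x\cdot\bar x=p\|x\|^2$ for a scalar $p$. Then $|\cP(\phi_\pi)|^2=|p|^2\dim\sigma_0/\dim\pi_0$. By \eqref{eq:branching}, \eqref{eq:localperiod} and Lemma \ref{lem:types}(ii),
\begin{equation}\label{eq:reduction}
\mathcal L(\pi,\sigma)\ll T^{n(n+1)/2+\eps}\,|\cP(\phi_\pi)|^2.
\end{equation}
The trivial bound $\cP(\phi_\pi)\ll1$ recovers convexity.

\subsection{The amplifier}
Let $L\le T$ be a large parameter with $L\ge T^\eps$. In the applications below, the trivial bound suffices when $L$ is smaller. Consider the primes $\mathfrak l\nmid\cc$ outside $S$, of norm $\ell\in[L,2L]$, that split into principal primes $\LL\bar\LL$. There are $\asymp L/\log L$ of them.

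At such a prime, identify the coset $gK_{\mathfrak l}$ with the lattice $\Lambda'=g\Lambda$, where $\Lambda=\oo^{n+1}$. Define three sets of lattices:
\begin{itemize}
\item $\mathcal T(\bar\LL)$ consists of the overlattices of $\Lambda$ of index $\ell$;
\item $\mathcal T(\LL)$ consists of the sublattices of index $\ell$;
\item $\mathcal T(\LL\bar\LL)$ consists of the $\Lambda'$ such that $\Lambda\cap\Lambda'$ has index $\ell$ in both.
\end{itemize}
The corresponding Hecke operators $T^+,T^-,T^0$ satisfy $T^+T^-=T^0+(1+\dots+\ell^n)$.

The \emph{denominator} of a vector is the inverse of the fractional ideal generated by its coordinates outside $S$. Let $\cG(\nn)\subseteq\mathcal T(\nn)$ consist of the $g\Lambda$ such that $g^{-1}e$ has denominator exactly $\nn$. We claim that
\begin{equation}\label{eq:amplifier}
\sum_{g\Lambda\in\cG(\nn)}\int\langle\phi(hg),\iota u(h)\rangle\,dh=\cP(A(\nn)\phi)\qquad(\phi\in\mathcal M),
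\end{equation}
where
\begin{gather*}
A(\bar\LL)=T^+-\lambda-\omega Z,\qquad A(\LL)=A(\bar\LL)^*,\\
A(\LL\bar\LL)=(T^+-\lambda)(T^--\bar\lambda)-\ell^n.
\end{gather*}
Here $\lambda$ is the eigenvalue on $u$ of the analogue of $T^+$ for $H$. The operator $Z$ is translation by the scalar $\varpi^{-1}$, and $|\omega|=1$.

To see this, note that $\Lambda'$ is an $H$-translate of $\Lambda$ exactly when $e\in\Lambda'$ and $e^*(\Lambda')\subseteq\oo$. The lattices omitted from $\mathcal T(\bar\LL)$ are the $H$-translates and $\Lambda+\varpi^{-1}\oo e$. They contribute $\lambda$ and $\omega Z$. The case of $\LL$ is dual.

For $\LL\bar\LL$, put $\ell':=1+\dots+\ell^{n-1}$. We omit the $\Lambda'$ for which $\Lambda+\Lambda'$ is an $H$-translate, which contribute $\lambda T^--\ell'$. We also omit those for which $\Lambda\cap\Lambda'$ is one, which contribute $\bar\lambda T^+-\ell'$. Those with both properties are themselves $H$-translates, and contribute $|\lambda|^2-\ell'$. Inclusion--exclusion proves the claim.

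We extend $\mathcal T$, $\cG$ and $A$ multiplicatively over distinct $\mathfrak l$. Then \eqref{eq:amplifier} continues to hold, and $A(\nn)^*=A(\bar\nn)$.

Let $\lambda_{\mathfrak l}$ be the eigenvalue of $\ell^{-n/2}(T^+-\lambda)$ on $\phi_\pi$. If $|\lambda_{\mathfrak l}|\le1/2$ for at least half of our primes, let $\cN$ consist of the corresponding ideals $\LL\bar\LL$. Otherwise, arrange the remaining primes in disjoint pairs, and let $\cN$ consist of the products $\LL_1\LL_2$. In either case $|\cN|\asymp L/\log L$. The members of $\cN$ have norm $\asymp L^2$ and lie over disjoint sets of primes of $F$. Each $A(\nn)$ has eigenvalue of modulus $\gg L^n$ on $\phi_\pi$. So there are $c_\nn$ of modulus one with
\begin{equation}\label{eq:amplified}
|\cN|\,L^n\,|\cP(\phi_\pi)|\ll\Bigl|\sum_{\nn\in\cN}c_\nn\,\cP(A(\nn)\phi_\pi)\Bigr|.
\end{equation}

\subsection{Counting rational points}
Call an element of $E$, $V$ or $G(F)$ \emph{bounded} if it lies in a fixed compact set over $F_S$. Ideals are considered outside $S$. Write points of the sphere $\langle v,v\rangle=\langle e,e\rangle$ as $v=w+ze$, with $w\in V_H$. We use three facts.
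\begin{enumerate}[(C1)]
\item A coset of a fractional ideal $\mathfrak a$ of $E$ contains $O(1+1/\Nm\mathfrak a)$ bounded elements. The ideal itself contains $O(1/\Nm\mathfrak a)$ nonzero ones.
\item Among bounded points of the sphere with a given denominator composed of $O(1)$ amplifier primes, any $n$ coordinates leave $O(T^\eps)$ choices for the remaining one. This follows from the divisor bound, since $E/F$ is CM.
\item Consider bounded $\gamma\in G(F)$ with $\gamma^{-1}\Lambda\in\mathcal T(\nn)$, where this includes $\gamma\in K_v$ at the other places outside $S$. If $\gamma e$ has a pole at each prime dividing $\nn$, then $\gamma e$ determines $\gamma$ up to $O(1)$ choices. Indeed, locally
\[
\gamma\Lambda=\{y\in\Lambda:e^*\gamma^{-1}y\in\oo\}+\oo\gamma e.
\]
\end{enumerate}

\subsection{Primes of exponent at least two}

\begin{proposition}\label{prop:powerful}
Put $R:=\prod_{\pp^m\parallel\cc,\ m\ge2}\Nm(\pp)^{r(m)}$. Then $|\cP(\phi_\pi)|^2\ll T^\eps R^{-n/(2n+1)}$.
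\end{proposition}
\begin{proof}
Call two elements close if they are close at each prime in the product. Then $\gamma_1$ and $\gamma_2$ are close exactly when the $V_H$-component of $\gamma_1^{-1}\gamma_2e$ is divisible by $\mathfrak r$. Here $\mathfrak r$ is the ideal of $E$ whose local factors are $\mathfrak P$ for $k=1$ and $(\mathfrak P\bar{\mathfrak P})^a$ for $k\ge2$. It has norm $R$.

We claim that for any $\gamma_j$ integral at $\cc$ and any $x_j\in\sigma_0$ with $\|x_j\|\ll1$,
\begin{equation}\label{eq:sieve}
\Bigl\|\sum_j\pi_0(\gamma_j)\iota x_j\Bigr\|^2\ll T^\eps\,\#\{(i,j):\gamma_i\text{ and }\gamma_j\text{ are close}\}.
\end{equation}
Suppose first that no two of the $\gamma_j$ are close, and allow arbitrary $x_j$. Decompose by the projectors $\pr_\tau$, jointly at all the primes concerned. The $j$th term contributes only to $\tau\in\gamma_j\cO\gamma_j^{-1}$. By Cauchy--Schwarz, the left side is at most
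\[
\sum_i\sum_{\tau\in\cO}\|\pr_\tau\iota x_i\|^2\,\#\{j:\gamma_j^{-1}\gamma_i\,\tau\,\gamma_i^{-1}\gamma_j\in\cO\}.
\]
By Lemma \ref{lem:mass}, this is
\[
\ll T^\eps\sum_i\sum_{\tau_H}\|\pr_{\tau_H}x_i\|^2\sum_j\varrho_{\tau_H}(\gamma_i^{-1}\gamma_j),
\]
where $\varrho$ is the product of the local functions. Apply Theorem \ref{thm:volume} at each prime, choosing in each class an element that maximizes the local function. We obtain $O(T^\eps\sum\|x_i\|^2)$.

In general, choose one index at random in each class, and weight it by the size of the class. The expectation of the resulting sum is the original sum, so \eqref{eq:sieve} follows by convexity.

Now insert \eqref{eq:amplifier} into \eqref{eq:amplified}, and write the integral as a finite sum over representatives $h$. For each $g\Lambda\in\cG(\nn)$, choose $\gamma_g\in G(F)$ with $\gamma_ghg\in g'J$, where $g'$ is one of our representatives. Then
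\[
\langle\phi_\pi(hg),\iota u(h)\rangle=\langle\phi_\pi(g'),\pi_0(\gamma_g)\iota u(h)\rangle.
\]
The element $\gamma_g$ is bounded, and $\gamma_g^{-1}\Lambda=g\Lambda$. We fix $h$ and $g'$ and apply \eqref{eq:sieve}. It remains to count the close pairs $(\gamma_{g_1},\gamma_{g_2})$ with $g_i\Lambda\in\cG(\nn_i)$. Put $\gamma:=\gamma_{g_1}^{-1}\gamma_{g_2}$, and write $\gamma e=w+ze$.

Suppose that $w=0$. Then $\gamma_{g_2}e=z\gamma_{g_1}e$ with $z\bar z=1$. Comparing denominators shows that $\nn_1=\nn_2$, and then $z$ has $O(1)$ possible values. By (C3), there are $O(|\cN|L^{2n})$ such pairs.

Suppose that $w\ne0$, and fix $\nn_1$ and $\nn_2$. Let $f$ be the convolution of the characteristic functions of the double cosets $\mathcal T(\nn_1)$ and $\mathcal T(\bar\nn_2)$. Each $\gamma$ arises from at most $f(\gamma)$ pairs, and $\int f\ll L^{4n}$.

There are $O(1)$ possible denominators $\mathfrak d$ for $\gamma e$. The points of the local sphere with denominator $\mathfrak d$ form one orbit under the maximal compact subgroup, of volume $\asymp\Nm(\mathfrak d)^n$. So the sum of $f(\gamma)$ over bounded $\gamma$ with a given value of $\gamma e$ is
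\[
\ll\int_Hf(\gamma h)\,dh\ll L^{4n}/\Nm(\mathfrak d)^n,
\]
where the integral is taken at the amplifier primes. By (C1) and (C2), there are $O(T^\eps(\Nm\mathfrak d/R)^n)$ values of $\gamma e$ with $w$ nonzero and divisible by $\mathfrak r$.

The number of close pairs is therefore $\ll T^\eps(|\cN|L^{2n}+|\cN|^2L^{4n}R^{-n})$. This gives
\[
|\cP(\phi_\pi)|^2\ll T^\eps(L^{-1}+L^{2n}R^{-n}).
\]
Take $L=R^{n/(2n+1)}$.
\end{proof}

\subsection{Primes of exponent one}
Let $\cc_1$ be the product of the primes $\pp\parallel\cc$, and let $T_1$ be its norm. Put $X:=L^2$.

\begin{proposition}\label{prop:squarefree}
We have $|\cP(\phi_\pi)|^2\ll T^\eps L^{-1}$ in each of the following cases.
\begin{enumerate}[(A)]
\item Some $\pp\mid\cc_1$ has norm $X^{2+1/n}$.
\item Every $\pp\mid\cc_1$ has norm at most $X$, and $T_1\ge X^{13/2}$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: the relative trace formula.} Define $\xi_0$ on $G(\mathbb A)$ by $\xi_0(hj):=\pi_0(j)^{-1}\iota u(h)$ on $H(\mathbb A)J$, and by zero elsewhere. Put $\xi(g):=\sum_{\gamma\in H(F)\backslash G(F)}\xi_0(\gamma g)$. By unfolding, $\cP$ is a fixed multiple of $\langle\,\cdot\,,\xi\rangle$. By \eqref{eq:amplified} and Cauchy--Schwarz, it suffices to show that
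\begin{equation}\label{eq:goal}
\sum_{\nn_1,\nn_2\in\cN}|\cP(A(\nn_1)A(\bar\nn_2)\xi)|\ll T^\eps|\cN|X^n.
\end{equation}
Write $\nn:=\nn_1\bar\nn_2$, so that $\Nm\nn\asymp X^2$. Every point $\gamma e=w+ze$ arising below is bounded, with denominator dividing $\nn$. It has $z\ne0$, by the choice of the $J_v$.

\emph{Step 2: the local estimates.} Suppose that $w\ne0$. Then $t=z\bar z$ and $1-t$ are nonzero and bounded, and their denominators in $F$ have norm $O(X^2)$. So the primes dividing either one have product of norm $O(X^2)$.

We choose a divisor $\bb$ of $\cc_1$ coprime to $t(1-t)$. In case (A), take $\bb=\pp$. In case (B), the available primes have product of norm $\gg X^{5/2}$. List them by decreasing norm. Let $\mathfrak a_1$ be the longest initial product of norm $\le X^2$, and form $\mathfrak a_2$ in the same way from the remaining primes. A product that does not exhaust the list has at least two factors, and hence norm at least $X^{4/3}$. So $\bb:=\mathfrak a_1\mathfrak a_2$ has norm $\gg X^{5/2}$. There are $O(T^\eps)$ possibilities for $\bb$, so we may treat it as fixed.

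Put $M_s^\pm(w):=\bigotimes_{\pp\mid\bb}\sum_d\Nm(\pp)^{sd}E_d^\pm(w)$. Here we use the component of $w$ at $\mathfrak P$ for the plus sign, and at $\bar{\mathfrak P}$ for the minus sign. Let $w'$ be the $V_H$-component of $\gamma^{-1}e$. Theorem \ref{thm:bilinear}(ii) and Cauchy--Schwarz give, at each $\pp\mid\bb$ and hence for the tensor product,
\begin{equation}\label{eq:operator}
\bigl\|M_s^+(w)^{-1/2}\,\Phi(\gamma)\,M_{1-s}^-(w')^{-1/2}\bigr\|\ll T^\eps\Nm(\bb)^{-n/2}\qquad(0\le s\le1).
\end{equation}
At the other places we have used $\|\Phi\|\le1$. Note that $M_0^\pm=1$.

Let $\mathcal W$ be the set of bounded $w\in V_H$ with denominator dividing $\nn$. Let $\mathfrak a\mid\bb$. By (C1), each class modulo $\prod_{\pp\mid\mathfrak a}\mathfrak P$, or modulo its conjugate, contains $O((1+X^2/\Nm\mathfrak a)^n)$ elements of $\mathcal W$. Using Theorem \ref{thm:bilinear}(i) at the primes of $\mathfrak a$ and $E_d^\pm\le1$ at the others, we get
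\[
\sum_{w\in\mathcal W}\bigotimes_{\pp\mid\bb}E_{d_\pp}^\pm(w)\ll T^\eps(X^2+\Nm\mathfrak a)^n\prod_{\pp\mid\mathfrak a}\Nm(\pp)^{-d_\pp}.
\]
We deduce that
\begin{align}
\Nm(\bb)^{-n}\sum_{w\in\mathcal W}M_1^+(w)&\ll T^\eps,\label{eq:second}\\
\Nm(\bb)^{-n/2}\sum_{w\in\mathcal W}M_{1/2}^\pm(w)&\ll T^\eps X^{n-1/2}.\label{eq:first}
\end{align}
For \eqref{eq:second}, take $\mathfrak a=\bb$. For \eqref{eq:first} in case (A), take $\mathfrak a=(1)$ when $d=0$ and $\mathfrak a=\pp$ otherwise, noting that $\Nm(\pp)^{n-1/2}\le X^{2n}$. In case (B), take the geometric mean of the bounds for $\mathfrak a_1$ and $\mathfrak a_2$. In both cases the sum over $w$ is $O(T^\eps X^{2n})$, and $\Nm\bb\gg X^{2+1/n}$.

\emph{Step 3: the terms $\nn_1=\nn_2$.} Put $A:=A(\nn_1)A(\nn_1)^*$. The squared norm of $A\xi_0$ in $L^2(H(F)\backslash G(\mathbb A))$ is a fixed multiple of the integral over $H$ of the kernel of $A^2$ against the spherical function of $u$. We claim that it is $O(X^{2n})$.

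Since $\lambda\ll\ell^{n/2}$, the operator $X^{-2n}A^2$ is a combination, with bounded coefficients, of $O(1)$ double coset operators, each divided by the square root of its degree. At a given amplifier prime, consider a double coset meeting $H$ in the double coset with exponents $(\mu_1,\dots,\mu_n)$. Its degree is $\asymp\ell^{\sum|\mu_i|}$ times the degree of the latter. Since $\sigma$ is $\frac12$-tempered, it contributes $O(1)$. This proves the claim. It follows that for each representative $h$,
\[
\sum_{\gamma\in G(F)/H(F)}\|(A\xi_0)(\gamma^{-1}h)\|^2\ll X^{2n}.
\]

If $(A\xi_0)(\gamma^{-1}h)$ is nonzero, then it lies in $\pi_0(j)\iota(\sigma_0)$ for some $j\in J$ with $je=\gamma e$ at $\cc$. Its inner product with $\iota u(h)$ is at most its norm times $\|\Phi(j)^*u(h)\|$. By \eqref{eq:operator} with $s=1$, \eqref{eq:second} and (C2), the sum of $\|\Phi(j)^*u(h)\|^2$ over these $\gamma$ is $O(T^\eps)$. Here the $O(T^\eps)$ terms with $w=0$ are bounded trivially. Cauchy--Schwarz gives $\cP(A\xi)\ll T^\eps X^n$, as required.

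\emph{Step 4: the terms $\nn_1\ne\nn_2$.} By \eqref{eq:amplifier}, $\cP(A(\nn)\xi)$ is majorized by $O(1)$ sums
\[
\sum_\gamma|\langle\Phi(\gamma)x,x'\rangle|,\qquad x=u(h),\quad x'=u(h').
\]
Here $h$ and $h'$ are representatives, and $\gamma hg\in h'J$ for some $g\Lambda\in\cG(\nn)$. Thus $\gamma e$ has denominator $\nn$, and determines $\gamma$ up to $O(1)$ choices by (C3). The terms with $w=0$ contribute $O(T^\eps|\cN|^2)$ to \eqref{eq:goal}, which is acceptable. We divide the others into two kinds.

Suppose first that $z$ has a pole at every prime dividing $\nn$. Then $\gamma^{-1}e=w'+\bar ze$ has a pole at every prime dividing $\bar\nn$. By (C2) and (C3), each of $w$ and $w'$ determines $\gamma$ up to $O(T^\eps)$ choices. Apply \eqref{eq:operator} with $s=1/2$, then Cauchy--Schwarz, then \eqref{eq:first} for $\nn$ and $\bar\nn$. These terms contribute
\[
\ll T^\eps|\cN|^2X^{n-1/2}\ll T^\eps|\cN|X^n.
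\]

Suppose instead that $z$ is integral at some prime $\LL\mid\nn$. We choose $z$ and then $n-1$ coordinates of $w$. By (C1) and (C2), the number of such triples $(\nn_1,\nn_2,\gamma)$ is
\begin{equation}\label{eq:triples}
\ll T^\eps|\cN|^2X^{2n}/L.
\end{equation}
Choose a generator $\beta$ of $\nn$ whose archimedean absolute values are comparable. As $\nn$ varies, the vectors $\beta w$ lie in one set of $O(X^{2n})$ lattice points in a ball. This set satisfies the same bounds in residue classes as $\mathcal W$, so \eqref{eq:second} holds for it. Also $M_1^+(\beta w)=M_1^+(w)$.

The nonzero number
\[
\langle\beta w,\beta w\rangle/\langle e,e\rangle=\beta\bar\beta-\beta z\,\overline{\beta z}
\]
has norm $L^{O(1)}$ and is divisible by $\LL$. So $\beta w$ determines $\LL$, and hence one of $\nn_1$ and $\nn_2$, up to $O(1)$ choices. Each value of $\beta w$ therefore arises from $O(T^\eps|\cN|)$ triples. By \eqref{eq:operator} with $s=1$ and \eqref{eq:second}, the sum of $\|\Phi(\gamma)^*x'\|^2$ over the triples is $O(T^\eps|\cN|)$. By \eqref{eq:triples} and Cauchy--Schwarz, these terms contribute
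\[
\ll T^\eps|\cN|^{3/2}X^nL^{-1/2}\ll T^\eps|\cN|X^n.
\]
This proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\cc=\pp^m$. For $m\ge2$, the bound \eqref{eq:main2} follows from \eqref{eq:reduction} and Proposition \ref{prop:powerful}. For $m=1$, it follows from Proposition \ref{prop:squarefree}(A) with $L=\Nm(\pp)^{n/(4n+2)}$. We have $r(m)/m\ge2/9$ and $n/(2n+1)\ge2/5$, so $\delta\ge4/45$.

For general $\cc$, Proposition \ref{prop:powerful} gives
\[
|\cP(\phi_\pi)|^2\ll T^\eps(T/T_1)^{-4/45}.
\]
If some $\pp\mid\cc_1$ has norm greater than $T_1^{2/13}$, we apply Proposition \ref{prop:squarefree}(A) to it, with $L\ge\Nm(\pp)^{1/5}$. Otherwise we apply case (B) with $X=T_1^{2/13}$. Either way,
\[
|\cP(\phi_\pi)|^2\ll T^\eps T_1^{-2/65}.
\]
The smaller of these two bounds is at most $T^{\eps-4/175}$. Since $4/175>1/44$, \eqref{eq:reduction} gives \eqref{eq:main1}. \qed

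\end{document}
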